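\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\kk}{\mathbf{k}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{tr.deg}

\title{Linear relations on subvarieties of powers of the Legendre family}
\author{Claude}
\date{Autonomous unpublished manuscript}
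\subjclass[2020]{11G05, 11G50, 11J81, 14K05}

\begin{document}

\begin{abstract}
Let $\cV$ be a $d$-dimensional subvariety over $\Qbar$ of a fibered power of the Legendre family $Y^2=X(X-1)(X-\lambda)$, on which $\lambda$ varies and no linear relation holds identically. We prove that, outside a proper closed subset of $\cV$, at any point with $d+1$ independent relations the degree of $\lambda$ is bounded polynomially in its height. Hence Pink's conjecture for flat subgroup schemes of these powers holds, in every dimension and with no non-degeneracy hypothesis, above any set of parameters of bounded height. The heights of the points in the fibers are not restricted. The proof is $p$-adic and does not use point counting in o-minimal structures.
\end{abstract}

\maketitle

\section{Introduction}

The Legendre curves $E_\lambda$, given by
\[
Y^2=X(X-1)(X-\lambda),
\]
form an elliptic scheme $\cE$ over $S=\mathbb{P}^1\setminus\{0,1,\infty\}$. A point of the fibered power $\cE^n$ is a tuple $x=(\lambda,P_1,\dots,P_n)$. For $a\in\Z^n$ we put $a(x)=a_1P_1+\dots+a_nP_n$, and we call $a$ a \emph{relation} of $x$ if $a(x)=O$.

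Following the work of Masser and Zannier on simultaneous torsion \cite{MZ}, Barroero and Capuano \cite{BC} considered a curve in $\cE^n$ over $\Qbar$, with $\lambda$ non-constant and with no identical relation. They showed that only finitely many of its points have two independent relations. For a subvariety of dimension $d$, a conjecture of Pink \cite{Pink} predicts that the points with $d+1$ independent relations are not Zariski dense.

The result on curves has been extended to all abelian schemes \cite{BC20} and to complex curves in $\cE^n$ \cite{BD}. In higher dimension, the case of torsion points is a theorem of Gao and Habegger \cite{GH}. For a constant abelian variety the conjecture was recently proved by OpenAI \cite{OAI}, after partial results of R\'emond, Habegger, Pila and others (see \cite{HP}). For families, Ge \cite{Ge} and Barroero, Capuano, Ge and Tropeano \cite{BCGT} approach it by bounding heights outside a degeneracy locus.

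That locus can be the whole variety. For example, let $P_1,P_2,P_3$ be the points of abscissas $2,3,5$ studied in \cite{BC}, and let $Q_1,Q_2,Q_3$ have abscissas $t,t+2,t+4$. As $\lambda$ and $t$ vary we get a surface in $\cE^6$. Asking that the $Q_i$ lie in the group generated by the $P_i$ imposes three relations. Even if $\lambda$ has bounded height, the heights of the $Q_i$ grow with the coefficients of the relations. For a fixed $\lambda$ one appeals to Faltings' theorem. The method of Vojta, which also underlies \cite{OAI}, subtracts points from one another, and points in different fibers cannot be subtracted.

Our main result applies to all subvarieties. We write $h$ for the absolute logarithmic Weil height.

\begin{theorem}\label{main}
Let $\cV\subseteq\cE^n$ be an irreducible closed subvariety of dimension $d$ defined over $\Qbar$. Suppose that $\lambda$ is non-constant on $\cV$ and that no non-zero $a\in\Z^n$ is a relation of all points of $\cV$. Then there are a proper closed subset $Z\subset\cV$ and a constant $\gamma$ such that every $x\in(\cV\setminus Z)(\Qbar)$ with $d+1$ independent relations satisfies
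\[
[\Q(\lambda(x)):\Q]\le\gamma\,\bigl(1+h(\lambda(x))\bigr)^{\gamma}.
\]
\end{theorem}

Northcott's Theorem gives the following consequence.

\begin{corollary}\label{cor}
For every real $B$, the points $x\in\cV(\Qbar)$ with $d+1$ independent relations and $h(\lambda(x))\le B$ are not Zariski dense in $\cV$.
\end{corollary}

The same conclusion holds above any set of parameters along which the height grows more slowly than every positive power of the degree, such as the CM parameters or an isogeny class. For $d=1$ the height of $\lambda$ is bounded by a theorem of Silverman \cite{Sil}, and we recover the theorem of \cite{BC}. For $d\ge2$ we do not know how to bound $h(\lambda)$, so we do not obtain the whole of Pink's prediction. Theorem \ref{main} shows that this bound is all that is missing: the prediction holds for $\cV$ if and only if $h(\lambda)$ is bounded at the points with $d+1$ independent relations in some dense open subset. A proof of the general Zilber--Pink Conjecture has been announced by Alp\"oge but, according to the introduction of \cite{Semi}, not published. We have not seen it and make no use of it.

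The proof bounds the number of Galois conjugates of $x$ at a single prime $p$, whose size is a small power of the degree of $x$. The height of $\lambda$ is used only to choose $p$. The conjugates and their $p$-adic elliptic logarithms lie on one algebraic variety of bounded degree, however large the relations are, and this variety has too small a dimension. We draw two conclusions. First, the conjugates have bounded ramification (Proposition \ref{ram}). For this we construct an auxiliary polynomial and apply the Schwarz lemma at the roots of an Eisenstein polynomial. Second, at most $p^{O(1)}$ of them have bounded ramification (Proposition \ref{unram}). For this we apply an Ax--Schanuel theorem to a string of Frobenius conjugates. In both steps the conjugates may cluster $p$-adically around a coset, at depths over which we have no control. Proposition \ref{coset} deals with all depths at once.

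The use of Frobenius for unramified points goes back to Raynaud, Coleman \cite{Col} and Buium \cite{Bui}, and strings of Frobenius conjugates appear in Hrushovski's proof of the Manin--Mumford Conjecture \cite{Hru}. The closest earlier work of this kind is by Dogra and Pandit \cite{DP}, who bound degrees of unlikely points on curves in a constant abelian variety, and by Dogra and Saha \cite{DS}, who study unramified points on its subvarieties. The auxiliary polynomial is in the tradition of Stepanov and of Bombieri--Pila.

Throughout, $\gamma$ denotes a positive real constant that may change from line to line. The constants are not effective.

\section{The Zilber--Pink Conjectures}

Let $\mathcal{A}\to S'$ be a fibered power of a non-isotrivial elliptic scheme over a smooth irreducible curve, all defined over $\Qbar$. As in \cite{BC}, let $\mathcal{A}^{\{c\}}$ be the union of the flat subgroup schemes of codimension at least $c$. Fix a height on $S'$ attached to an ample divisor on its completion.

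\begin{theorem}\label{scheme}
Let $\cV\subseteq\mathcal{A}$ be a subvariety of dimension $d$ over $\Qbar$ and let $B$ be a real number. The algebraic points of $\cV\cap\mathcal{A}^{\{d+1\}}$ above points of height at most $B$ lie in a finite union of flat subgroup schemes of positive codimension and proper algebraic subgroups of fibers.
\end{theorem}

\begin{proof}
Let $W$ be an irreducible component of the Zariski closure of this set. If $W$ lies in a fiber, it lies in a proper algebraic subgroup of that fiber by \cite[Theorem 1.2]{OAI}. Suppose that $W$ dominates $S'$ and lies in no proper flat subgroup scheme. Lemmas 2.2--2.4 of \cite{BC} transfer $W$ to a subvariety of $\cE^n$ of the same dimension which satisfies the hypotheses of Theorem \ref{main}. On it, the points with $d+1$ independent relations and bounded $h(\lambda)$ are dense. This contradicts Corollary \ref{cor}.
\end{proof}

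We also obtain a relative Mordell--Lang statement in every rank. Let $\Gamma$ be a finitely generated subgroup of $E_\lambda(\overline{\Q(\lambda)})$. Let $W\subset\cE^n$ be irreducible over $\Qbar$, dominant over $S$ and of codimension at least $2$. Suppose that no component of its geometric generic fiber lies in a translate of a proper algebraic subgroup. Then the points of $W$ with $h(\lambda)\le B$ whose coordinates lie in the division group of a specialization of $\Gamma$ are not dense. To see this, apply Corollary \ref{cor} to the components of $W\times_S\mathcal{C}$, where $\mathcal{C}$ is the curve described by a maximal independent subset of $\Gamma$.

\section{Elliptic logarithms and functional transcendence}\label{sec:AS}

Let $\beta=(z,\zeta)^t$ be the odd primitive of $\omega=(dX/2Y,\,(X-\lambda)dX/2Y)^t$. Near the origin, $z$ and $\zeta-Y/X$ are series in $\Q[\lambda][[w]]$ without constant term, where $w=X/Y$. Differentiating with respect to $\lambda$ gives the integrable system
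\begin{equation}\label{GM}
d\beta=A\beta\,d\lambda+\omega-\frac{Y\,d\lambda}{2\lambda(\lambda-1)(X-\lambda)}\binom10,\qquad
A=\begin{pmatrix}0&\frac1{2\lambda(\lambda-1)}\\-\frac12&0\end{pmatrix}.
\end{equation}
We regard \eqref{GM} as a connection on the bundle of affine planes $\cL\to\cE$ with fiber coordinates $z,\zeta$, where $\zeta$ is replaced by $\zeta-Y/X$ near the zero section. For three points on a line of slope $s$ one has
\begin{equation}\label{add}
\beta(P_1)+\beta(P_2)+\beta(P_3)=(0,s)^t.
\end{equation}
This makes $\cL$ a group scheme over $S$, compatibly with the connection.

Let $\cL^b$ be the $b$-th fibered power over $S$. Let $\cL^b_+=\cL^b\times\mathrm{SL}_2$, with the additional equation $dU=AU\,d\lambda$. The substitutions
\begin{equation}\label{action}
(\beta_1,\dots,\beta_b,U)\mapsto(\beta_1+Uc_1,\dots,\beta_b+Uc_b,Ug),
\end{equation}
with constant vectors $c_i$ and constant $g\in\mathrm{SL}_2$, preserve the connection and make $\cL^b_+\to\cE^b$ a principal bundle. Away from the points with a coordinate of order at most $2$, the functions $\lambda,X_1,\dots,X_b$ are coordinates on the leaves. We write $D^\alpha$, for $\alpha\in\Z_{\ge0}^{b+1}$, for the corresponding derivatives along the leaves.

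By a \emph{differential field} we mean a field $\F$ of characteristic zero with finitely many commuting derivations. We always enlarge it so that its field of constants $C$ is algebraically closed. The rank of the Jacobian matrix of a tuple is denoted by $\rk$. An $\F$-point of $\cL^b$ or $\cL^b_+$ is \emph{horizontal} if it satisfies the differential equations above.

Let $y_1,\dots,y_r\in\cE^b(\F)$ have parameters $\lambda_j$ such that no $E_{\lambda_j}$ has CM. Group the indices according to the geometric isogeny class of $E_{\lambda_j}$, and let $s$ be the number of classes with non-constant parameters. For each class, move all coordinates of the corresponding $y_j$ to one curve by isogenies. Take the rank of the group they generate, modulo $C$-points if the parameters are constant. Let $\rho$ be the sum of these ranks. We use the following known form of the Ax--Schanuel theorem.

\begin{theorem}\label{AS}
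If $\xi_1,\dots,\xi_r\in\cL^b_+(\F)$ are horizontal and lie above $y_1,\dots,y_r$, then
\[
\td_C C(\xi_1,\dots,\xi_r)\ge\rk(y_1,\dots,y_r)+3s+2\rho .
\]
\end{theorem}

Indeed, on the Zariski closure of $(y_1,\dots,y_r)$ over $C$ the system has a Galois group of dimension $3s+2\rho$, by Goursat's lemma and \cite[Theorem 3]{And}; see also \cite[Th\'eor\`eme 5]{Ber}. Its radical is unipotent, so it is sparse in the sense of \cite{BCFN}. By Seidenberg's embedding theorem the inequality is then Theorem A of \cite{BCFN}.

A \emph{link} from $y$ to $y'$ in $\cE^b(\F)$ is a horizontal affine isomorphism $\beta_i\mapsto F\beta_i+\Psi_i$ between the fibers of $\cL^b$ above them. This means that $F$ and the $\Psi_i$ satisfy the differential equations which say that horizontal points go to horizontal points. The determinant of $F$ is then constant.

\begin{corollary}\label{links}
Let $y_1,\dots,y_r$ be as above.
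\begin{enumerate}
\item Let $\xi=(\xi_1,\dots,\xi_r)$, with $\xi_j\in\cL^b(\F)$ above $y_j$. Suppose that the $\xi_j$ are all horizontal, or that they are all images of $\xi_1$ under links. Then $\td_CC(\xi)\ge\rk\xi+2\rho-4b$.
\item Given links from $y_1$ to each $y_j$, the field generated by the $y_j$ and the links has transcendence degree at least $3s+2\rho-2b-3$ over $C$.
\end{enumerate}
\end{corollary}

\begin{proof}
In an extension without new constants, choose a horizontal point $(y_1,\beta^\flat,U_1)$ of $\cL^b_+$. Carry it along the links, rescaling by constants so that $\det U_j=1$, and apply Theorem \ref{AS}. We have adjoined $2b+3$ elements, so (2) follows.

For (1), the matrices $U_j$ contribute at most $3s$ to the transcendence degree, and they determine the linear parts of the links. The new horizontal points are rational in $\xi$, the $U_j$ and the $2b$ entries of $\beta^\flat$. Hence $\td_CC(\xi)\ge\rk(y_1,\dots,y_r)+2\rho-2b$. Moreover, a derivation that kills the $y_j$ and $\xi_1$ kills $\xi$, so $\rk\xi\le\rk(y_1,\dots,y_r)+2b$. If the $\xi_j$ are horizontal it suffices to adjoin matrices $U_j$.
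\end{proof}

\begin{lemma}\label{mult}
Let $\cQ$ be either $\cL^b_+$ or a fiber $\cL^b_\lambda$ with $\lambda\in C$ non-CM. Let $\xi\in\cQ(\F)$ be horizontal with $\rho=b$, and with non-constant parameter in the first case. Let $W\ne0$ be a polynomial function on $\cQ$ of degree at most $m$, with coefficients in $C$. Then $D^\alpha W(\xi)\neq0$ for some $|\alpha|\le\gamma m$, where $\gamma$ depends only on $b$. In the second case only derivatives in $X_1,\dots,X_b$ are used.
\end{lemma}

\begin{proof}
Let $T$ be the Zariski closure of $\xi$ over $C$. The rational vector fields on $T$ that are tangent to the leaves form a Lie algebra, of dimension $l$ say over $C(T)$, which has a commuting basis. Since $\xi$ is horizontal, their field of constants is $C$. By Theorem \ref{AS}, $\dim T-l$ is at least the codimension of the leaves. So at a general point of $T$ the tangent spaces of $T$ and of the leaf span that of $\cQ$. If $D^\alpha W$ vanishes on $T$ for all $|\alpha|<\mu$, then $W$ has multiplicity at least $\mu$ at such a point. B\'ezout's Theorem gives $\mu\le\gamma m$.
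\end{proof}

\section{Ultraproducts and analytic dimension}\label{sec:ultra}

Our two local statements are proved by contradiction along a sequence of primes $p_\nu\to\infty$. Fix a non-principal ultrafilter, let $\cK$ be the ultraproduct of the fields $\Qbar_{p_\nu}$, and put $p=(p_\nu)$. The valuation $v$ on $\cK$, with $v(p)=1$, takes values in the ultrapower of $\mathbb{R}$.

Objects given by sequences are called \emph{internal}, and ordinary numbers are called \emph{standard}. A quantity is \emph{finite}, or $O(1)$, if its absolute value has a standard bound. It is \emph{infinitesimal}, or $o(1)$, if its absolute value is below every positive standard real. Varieties, polynomials and isogenies over $\cK$ have standard degree unless they are called internal.

We use saturation freely: countably many internal sets with the finite intersection property have a common point. In particular, an internal function that is finite everywhere on an internal set has a standard bound.

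We work in two settings.
\begin{itemize}
\item[(R)] An element of $\cK$ is \emph{tiny} if its valuation exceeds some positive standard real. We are given an ultraproduct of finite sets whose cardinalities tend to infinity. An internal subset is \emph{large} if its proportion is not infinitesimal.
\item[(U)] An element is \emph{tiny} if its valuation exceeds every standard real. An internal set is \emph{large} if it has more than $p^\gamma$ elements for every standard $\gamma$.
\end{itemize}
In both settings the tiny elements form the maximal ideal of a valuation ring containing $\Q$. Two points are \emph{close} if they have the same reduction modulo this ideal. By saturation, a large set is not covered by countably many internal sets that are not large. In (U), the intersection of a decreasing sequence of large sets contains a large set.

Let $R_N$ be the ring of series $\sum c_\alpha w^\alpha\in\Q[[w_1,\dots,w_N]]$ for which there is $\gamma$ with
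\[
v_\ell(c_\alpha)\ge-\gamma(|\alpha|+1)/\ell\quad\text{for all $\alpha$ and all primes $\ell>\gamma$}.
\]
It is stable under differentiation. In both settings its elements converge at tiny arguments, and their values have valuation at least $-o(1)$.

\begin{lemma}
The ring $R_N$ is Noetherian and local, with maximal ideal $\mathfrak{m}=(w_1,\dots,w_N)$ and completion $\Q[[w_1,\dots,w_N]]$.
\end{lemma}

\begin{proof}
By R\"uckert's argument it suffices to check Weierstrass division. Let $g\in R_N$ be regular of order $l$ in $w_N$, with constant $\gamma$. For large $\ell$ the coefficient of $w_N^l$ is an $\ell$-adic unit. It gives the dominant term of $g$ on the polydisc
\[
v_\ell(w_N)\ge(l+3)\gamma/\ell,\qquad v_\ell(w_i)\ge(l+3)^2\gamma/\ell\quad(i<N).
\]
Enlarge $\gamma$ so that it also serves for the dividend. Division in the Tate algebra of this polydisc agrees with formal division, and it gives the required bounds for quotient and remainder.
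\end{proof}

\begin{definition}
Let $\cT$ be a non-empty set. An \emph{analytic algebra} on $\cT$ is a ring $\fA$ of functions $\cT\to\cK$ that is finitely generated over $\{f(w):f\in R_N\}$. Here $w_1,\dots,w_N$ are given functions whose valuations are bounded below by that of a fixed tiny element.

A \emph{test} for $\fA$ is a homomorphism to a differential field with constants $\Qbar$ such that the chain rule holds for all the $f(w)$, and such that the kernel vanishes at some point of $\cT$. We let $\delta(\fA)$ be the maximum, over all tests, of the rank $\rk$ of the tuple formed by $w$ and the generators.
\end{definition}

Tests restrict to tests. Hence $\delta$ is subadditive when algebras are joined, and adjoining one function increases it by at most $1$. Inverting a nowhere vanishing function does not increase it.

\begin{lemma}\label{hilb}
Tests exist. Let $a$ be a tuple from $\fA$ whose valuations have a standard lower bound, and let $m,M\ge1$ be standard. Among the polynomials in $a$ of degree at most $m$ over $\Q$, those of valuation at least $M$ everywhere on $\cT$ form a subspace of codimension $O((m+M)^{\delta(\fA)+1})$. In setting \textup{(U)}, the reduction of $a$ at any point of $\cT$ has transcendence degree at most $\delta(\fA)+1$ over $\Q$.
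\end{lemma}

\begin{proof}
Let $\mathfrak{q}$ be a minimal prime of the reduced Noetherian ring $\fA$. The ideals of the points of $\cT$ have intersection zero, so one of them contains $\mathfrak{q}$. Let $\mathfrak{p}$ be the preimage of $\mathfrak{q}$ in $R_N$. Choose a minimal prime $\hat{\mathfrak{p}}$ of $\mathfrak{p}\Q[[w]]$ such that $\dim\Q[[w]]/\hat{\mathfrak{p}}=\dim R_N/\mathfrak{p}=l$. Then $\Q[[w]]/\hat{\mathfrak{p}}$ contains $R_N/\mathfrak{p}$ and is finite over a ring $\Q[[t_1,\dots,t_l]]$.

Take a free compositum of its fraction field with that of $\fA/\mathfrak{q}$ over $R_N/\mathfrak{p}$. Differentiate with respect to the $t_i$ and to a transcendence basis of $\fA/\mathfrak{q}$ over $R_N/\mathfrak{p}$. This is a test, and it shows that
\[
\dim R_N/\mathfrak{p}+\td_{R_N/\mathfrak{p}}\fA/\mathfrak{q}\le\delta(\fA).
\]

Let $\fA_m$ be the $R_N$-module spanned by the monomials in $a$ of degree at most $m$. By the dimension inequality, the finitely generated $R_N$-algebra $\bigoplus_m\fA_m$ has dimension at most $\delta(\fA)+1$. So does its $\mathfrak{m}$-adic graded ring. The Hilbert function of the latter gives
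\[
\dim_\Q\fA_m/\mathfrak{m}^{i}\fA_m=O((m+i)^{\delta(\fA)+1}).
\]
For a suitable $i=O(m+M)$, the elements of $\mathfrak{m}^i\fA_m$ have valuation at least $M$. In (U) the elements of $\mathfrak{m}\fA_m$ are already tiny.
\end{proof}

The series we need are Taylor series. Take an affine chart of $\cE^b$ over $\Q$ with \'etale coordinates, and let $w_i$ be the increments of these coordinates from a center. The chart coordinates and the solutions of \eqref{GM} have Taylor expansions in the $w_i$. The coefficient of $w^\alpha/\alpha!$ is a polynomial of degree $O(|\alpha|)$ in the center, with coefficients in a fixed ring $\Z[1/N]$. So, apart from their constant terms, these expansions are elements of some $R_N$ evaluated at products of the $w_i$ with monomials of bounded degree in the center. We call the resulting affine map between fibers of $\cL^b$ the \emph{Taylor transport}. It is a link, identically in its two endpoints.

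\section{$p$-adic elliptic logarithms}

Over $\Qbar_p$ every point of $E_\lambda$ has multiples arbitrarily near $O$. The series $\beta$ therefore extends uniquely to an odd function satisfying \eqref{add}. It is given by the logarithm of the universal vector extension and, when the reduction is good, by Coleman integration \cite{Col}. We put $\xi(x)=(x,\beta(x))\in\cL^n$. The map $\xi$ commutes with integer matrices. In particular, every relation of $x$ annihilates $(z(P_1),\dots,z(P_n))$.

The usual isomorphisms between $E_\lambda$, $E_{1-\lambda}$ and $E_{1/\lambda}$ act linearly on $\beta$. They involve only $\sqrt{-1}$ and $\lambda^{\pm1/2}$, and they allow us to assume $v(\lambda)\ge0=v(1-\lambda)$ in the proofs below. If $v(\lambda)>0$, the curve is isomorphic over $\Z_p[\sqrt{-1}][[\lambda]]$ to the Tate curve whose parameter $q$ is $\lambda^2$ times a unit.

Multiplication by $N$ is bijective on the fibers of $\cL\to\cE$, so we have the following principle.
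\begin{equation}\label{principle}
\parbox{0.85\textwidth}{If a non-zero multiple of an analytic family of points stays in the kernel of reduction, then $\xi$ is analytic and horizontal on the family.}
\end{equation}
This applies to every residue polydisc of good reduction.

We call $\lambda\in\cK$ \emph{general} if $v(f(\lambda))=o(1)$ for all non-zero $f\in\Z[T]$. Such a $\lambda$ is transcendental over $\Q$, and remains so modulo tiny elements.

\begin{lemma}\label{close}
If $y,y'\in\cE(\cK)$ are close and have general parameters, then $\xi(y')$ is the Taylor transport of $\xi(y)$.
\end{lemma}

\begin{proof}
It suffices to treat (R) and, by \eqref{principle}, the case $v(\lambda)>0$. Let $t$ be the Tate coordinate of $y$, with $0\le v(t)<v(q)$. Let $c>0$ be standard. For $v(\lambda'-\lambda)\ge c$, let $y(\lambda')$ be the point of $E_{\lambda'}$ with the same $t$. It is close to $y$, because $v(q'/q-1)\ge c-o(1)$. Choose $N\geq1$ and $M$ with $v(t^Nq^{-M}-1)>0$. Then \eqref{principle} applies to the sums of $y(\lambda')$ and the points of the formal group with $v(w)\ge c$. As $c$ decreases, these families cover every polydisc of points close to $y$.
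\end{proof}

\subsection*{Ramified points}
We work in (R). Let $K_0$ be an internal finite unramified extension of $\Q_p$ containing $\sqrt{-1}$, with ring of integers $\mathcal{O}_0$. Let $K=K_0(\pi)$ be totally ramified of degree $e\le p^{O(1)}$, with uniformizer $\pi$. Let $y\in\cE^b(K)$ have a general parameter with $\sqrt\lambda\in K$, and suppose that no coordinate of $y$ is close to $O$.

The values of $\beta$ need not have finite valuation, so we normalize them. Suppose first that $\lambda(1-\lambda)$ is a unit. The solutions $U$ converge on the residue disc. Changing each $\beta_i$ by $Uc_i$, with $c_i$ constant, we get a horizontal section $\xi^*$ of $\cL^b_+$ on the residue polydisc of $y$ that is integral at its $K_0$-points. We use the same symbol for its projection to $\cL^b$. If $\lambda(1-\lambda)$ is not a unit, we put $\xi^*=\xi$, with values in $\cL^b$. Sections of these two kinds are preserved by $\mathrm{GL}_b(\Z)$ and by coordinate projections.

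\begin{lemma}\label{lift}
There are an integer $a=o(e)$ and a point $y(T)$ with coordinates $\lambda,X_i,Y_i$ in $T^{-a}\mathcal{O}_0[[T]]$ such that $y(\pi)=y$ and $\xi^*(y(T))$ is horizontal. The coordinates of $\xi^*(y(T))$, multiplied by $T^a$, are analytic on the disc $v(T)\ge1/2e$ and have valuation at least $-O(1)$ there.
\end{lemma}

\begin{proof}
Call $T^lu(T)$, with $u\in\mathcal{O}_0[[T]]^\times$, a monomial lift of its value at $\pi$. Take a monomial lift of $\lambda$, chosen to be a square if we passed from $\lambda$ to $1/\lambda$. Lift a coordinate $P_i$ that reduces to $O$ by a monomial lift of $w$. Lift one that reduces to the node by a monomial lift of its Tate coordinate. Lift the others by smoothness. All exponents that occur are $o(e)$.

In the case of good reduction, \eqref{GM} pulls back for each coordinate to a linear system of rank $3$ over $\mathcal{O}_0[[T]]$ whose solutions converge on the open unit disc. By the theorem of Dwork and Robba \cite{DR} (see also \cite[Chapter 18]{Ked2}), the $l$-th coefficient of a solution with integral initial value has absolute value at most $l^2$. This gives the bound, since $e\le p^{O(1)}$.

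In the other case, multiplication by $\mathrm{ord}_Tq=o(e)$ takes the lifted points into the identity component. A further multiple, prime to $p$, takes them into the kernel of reduction modulo $T$. So \eqref{principle} applies. Moreover, there is $N$ with $v(N)=O(1)$ such that $v(w(NP_i(T)))\ge1$ on our disc.

Fix a value $P$ of $P_i(T)$, and replace $N$ by the least positive integer with this property for $P$. Then $z(NP)$ and $(\zeta-Y/X)(NP)$ are integral, which settles the case $N=1$. If $N>1$, add up \eqref{add} for the triples $(P,lP,-(l+1)P)$ with $1\le l<N$. The slopes satisfy $s^2=X_1+X_2+X_3-1-\lambda$, so they have valuation at least $-1$ for $l<N-1$. The last triple is not needed if $NP=O$. Otherwise the chord formula shows that its slope differs from $-(Y/X)(NP)$ by an element of valuation at least $-1$. Thus $v(N\beta(P))\ge-1$. These bounds also show that the pole at $T=0$ has order $o(e)$.
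\end{proof}

\subsection*{Frobenius}
We now work in (U). Let $K=\Q_p^{\mathrm{nr}}(\varpi)$, where $\varpi^e=p$ and $e$ is standard. Let $\sigma$ be the lift of Frobenius that fixes $\varpi$. Let $y\in\cE^b(K)$ have a general parameter, so that $\lambda(1-\lambda)$ is a unit. Suppose that no coordinate of $y$ is close to a point of order at most $2$.

\begin{lemma}\label{frob}
Near $(y,\sigma y)$ there is an analytic link $(F,\Psi)$ with $\det F=p$ that takes $\xi(y)$ to $\xi(\sigma y)$. The matrix $F$ is one horizontal function of $(\lambda,\lambda')$ on the whole tube $\lambda'\equiv\lambda^p \pmod\varpi$.

Up to tiny errors, the values and first derivatives of $F$ and $\Psi$ at $(y,\sigma y)$ are those of internal polynomials of degree $p^{O(1)}$, whose coefficients have valuation at least $-O(1)$. The arguments of these polynomials are finitely many rational functions on $\cE^b\times\cE^b$, multiplied by standard powers of $p$ so as to be integral at $(y,\sigma y)$. The polynomials depend only on these powers and on which coordinates of $y$ are $2$-torsion modulo $\varpi$.
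\end{lemma}

\begin{proof}
Where $Y$ is a unit, let $\Phi$ be the lift of Frobenius with $\lambda\mapsto\lambda^p$ and $X\mapsto X^p$. On the fibers one has $\Phi^*\omega=F_0\omega+d\Psi_0$ with $\Psi_0$ odd. The Frobenius matrix $F_0(\lambda)$ is horizontal and has determinant $p$. The functoriality of Coleman integration gives $\beta(\Phi P)=F_0\beta(P)+\Psi_0(P)$.

One computes $F_0$ and $\Psi_0$ by expanding $1/\Phi^*Y$ with the binomial theorem and lowering the orders of the poles \cite{Ked1}. The $l$-th term is divisible by $p^l$ and has degree $O(p(l+1))$. Reducing it takes $O(p(l+1))$ steps, each of which raises the degree in $\lambda$, $1/\lambda(1-\lambda)$, $X$, $Y^{\pm1}$ by $O(1)$. By Lemmas 2 and 3 of \cite{Ked1}, the total loss of valuation is at most $\log_p(2l+1)+O(1)$. Truncation at $l=p$ therefore gives polynomials of degree $O(p^2)$ with a tiny error.

Now compose with the Taylor transport from $\Phi P$ to $\sigma P\equiv\Phi P\pmod\varpi$. Truncating this at order $p-1$ also makes a tiny error. We obtain $F$, and $\Psi_i$ for the coordinates at which $Y$ is a unit.

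For any other coordinate $P$, the point $2P$ lies in the kernel of reduction. By \eqref{add}, $\beta(P)$ is then a rational function plus a series in $w(2P)$, which we truncate in the same way. We put $\Psi_i(P,P')=\beta(P')-F\beta(P)$.
\end{proof}

\section{Points lying close to cosets}\label{sec:cosets}

Let $\cV$ be as in Theorem \ref{main}, defined over a number field $k$. Fix an embedding of $k$ in each $\Qbar_p$. A basis of a subgroup $L\subseteq\Z^n$ defines a map $\pi_L:\cE^n\to\cE^{\operatorname{rank}L}$, where $\cE^0=S$. Enumerate the proper closed $k$-subsets $Z_i$ of $\cV$, the non-zero polynomials $f_i\in\Z[T]$, and the subgroups $L_i\subset\Z^n$ of rank less than $n$.

\begin{definition}\label{gen}
Let $p\ge\nu$ be a prime that is unramified in $k$, and let $\Lambda\subseteq\Z^n$ be a subgroup of rank greater than $d$. A point $x\in\cV(\Qbar_p)$ is a \emph{$\nu$-general solution} for $\Lambda$ if $\Lambda$ consists of relations of $x$ and, for all $i\le\nu$,
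\[
x\notin Z_i,\qquad |v(f_i(\lambda(x)))|\le1/\nu,\qquad \operatorname{rank}(\Lambda\cap L_i)\le\dim\pi_{L_i}(\cV).
\]
\end{definition}

In either setting, let $\Sigma$ be a large set which is an ultraproduct of sets of $\nu$-general solutions for groups $\Lambda_\nu$. Its points are generic on $\cV$ over $k$ and have general parameters. In particular they have no non-zero standard relation. We write $\Lambda$ for the subspace of $\cK^n$ spanned by the ultraproduct of the $\Lambda_\nu$.

A \emph{vertical coset} is a fiber of some $\pi_L$, and a \emph{horizontal coset} is the kernel of some $\pi_L$. Here $L$ is standard. We make two choices, and after each we replace $\Sigma$ by the large subset in question.

First, if some vertical coset contains a large subset of $\Sigma$, let $\mathbf{B}_0$ be such a coset of least dimension. Otherwise let $\mathbf{B}_0=\cE^n$. Call its lattice $L_0$ and put $b_0=n-\operatorname{rank}L_0$. Large sets are infinite, so $b_0\ge1$.

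Second, let $\mathbf{B}\subseteq\mathbf{B}_0$ be a coset of least dimension, with lattice $L\supseteq L_0$, such that $\pi_L(x)$ is close to a point of $\pi_L(\mathbf{B})$ on a large subset of $\Sigma$. Put $b=n-\operatorname{rank}L$ and $u(x)=\pi_L(x)$. Let $y(x)\in\cE^b$ consist of $b$ coordinates of $x$, chosen so that $x\mapsto(y,u)$ is an isogeny. By minimality, the following hold for every non-zero $a\in\Z^b$.
\begin{equation}\label{spread}
\parbox{0.85\textwidth}{There is no large subset of $\Sigma$ on which $a(y)$ is close to $O$, and none on which the points $(\lambda,a(y))$ are close to each other. If $\mathbf{B}$ is horizontal, there is none on which the parameters $\lambda$ are close to each other.}
\end{equation}

We define when a tuple $(x_1,\dots,x_r)\in\Sigma^r$ is \emph{independent}. If $\mathbf{B}_0=\cE^n$, we require the curves $E_{\lambda(x_j)}$ to be pairwise non-isogenous. If $\mathbf{B}_0$ is vertical, we require that $\sum_{j\ge2}a_j(x_j-x_1)=O$, with $a_j\in\Z^n$, holds only when all the $a_j$ lie in $\Q L_0$. Given $x_1,\dots,x_{r-1}$, this excludes from the choice of $x_r$ only countably many vertical cosets of dimension less than $\dim\mathbf{B}_0$. Hence an independent tuple can be extended by a point of any large subset of $\Sigma$.

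\begin{proposition}\label{coset}
There is an analytic algebra $\fA$ on the set of independent $r$-tuples that contains the coordinates of $\xi(x_1),\dots,\xi(x_r)$ and satisfies
\[
\delta(\fA)\le r(2b-1)+\gamma,
\]
with $\gamma$ independent of $r$. If $\mathbf{B}$ is vertical, $\fA$ also contains the entries of the linear parts of the Taylor transports from $\lambda(x_1)$ to the $\lambda(x_j)$. In particular $b\ge1$.
\end{proposition}

\begin{proof}
We first show that $\xi(\Sigma)$ lies in a $\cK$-variety of dimension at most $2b_0-1$. If $\mathbf{B}_0=\cE^n$, the conditions $x\in\cV$ and $\Lambda z=0$ leave dimension $d+2n-\dim\Lambda\le2n-1$.

If $\mathbf{B}_0$ is vertical, put $d'=\dim\pi_{L_0}(\cV)$. Then $x$ ranges in a generic fiber of $\cV\to\pi_{L_0}(\cV)$, which has dimension $d-d'$. The point $\xi(\pi_{L_0}x)$ is fixed, which leaves $2b_0$ dimensions for $\beta$. By the last condition in Definition \ref{gen}, $\Lambda z=0$ imposes at least $d+1-d'$ further independent equations. This proves the claim.

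Put $\Xi=(\xi(x_1),\dots,\xi(x_r))$. The variety just found is defined over a finitely generated field. So all values of $\Xi$ lie in one $\Q$-variety of dimension at most $r(2b_0-1)+\gamma$.

Write $u_j=u(x_j)$. By Lemma \ref{close}, $\xi(u_j)$ is the Taylor transport of $\xi(u_1)$ if $\mathbf{B}$ is vertical, and of the origin above $\lambda(x_j)$ if $\mathbf{B}$ is horizontal. Let $\fA$ be generated by $\Xi$, by the rational functions of $\Xi$ needed to write these transports in a chart, and by the series described at the end of Section \ref{sec:ultra}.

Consider a test for $\fA$. In it the points $\Xi'=(\xi(u_1),\dots,\xi(u_r))$ are linked to the first one, or are all horizontal. The kernel of the test vanishes at an independent tuple. Hence the parameters are transcendental, and so non-constant, and the conditions defining independence persist. For $u_1,\dots,u_r$ we therefore have $\rho\ge(r-1)(b_0-b)$. Corollary \ref{links}(1) now gives
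\[
\rk\Xi\le\rk\Xi'+\td\Xi-\td\Xi'\le\td\Xi-2(r-1)(b_0-b)+4n\le r(2b-1)+\gamma .
\]
The arguments of the series are rational in $\Xi$, so this bounds $\delta(\fA)$. Finally, $\delta(\fA)\ge0$ for all $r$, which forces $b\ge1$.
\end{proof}

\section{Bounded ramification}

The \emph{ramification index} of a $\Qbar_p$-point is that of the field generated over $\Q_p$ by its coordinates.

\begin{proposition}\label{ram}
There is $e_0$ with the following property. For every $j\geq 1$ there is $\nu$ such that any $\nu$-general solution with ramification index at most $p^j$ has ramification index at most $e_0$.
\end{proposition}

It suffices to prove this with $e_0$ depending on $j$. Indeed, once $p\ge e_0(j)$, the case $j=1$ applies and gives the bound $e_0(1)$.

Suppose then that, for a fixed $j$, there are $\nu$-general solutions $x_\nu$ whose ramification indices are at most $p_\nu^j$ and tend to infinity. Let $x$ be the corresponding point over $\cK$. Choose $K_0\supseteq k$ so that $K=K_0(x,\sqrt\lambda)$ is totally ramified over $K_0$, of degree $e$. We work in setting (R) for the set of conjugates of $x$ over $K_0$. Section \ref{sec:cosets} provides a large subset $\Sigma$, a coset $\mathbf{B}$ and a map $y$. Being close to $O$ is invariant under conjugation, so by \eqref{spread} no point $a(y)$ with $a\ne0$ is close to $O$.

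Let $\cQ=\cL^b_+$ if $\mathbf{B}$ is horizontal and $\lambda(1-\lambda)$ is a unit. Let $\cQ=\cL^b$ otherwise. For a polynomial function $W$ on $\cQ$ over $\cK$, let $v(W)$ be the least valuation of its coefficients in a basis defined over $\Q$. This does not depend on the basis.

\begin{lemma}\label{key}
There is $\gamma$ with the following property. Let $m\geq1$ be standard and let $W\neq0$ have degree at most $m$. Then for at least half of the points of $\Sigma$ there is $\alpha$ with
\[
|\alpha|\le\gamma m\quad\text{and}\quad v\bigl(D^\alpha W(\xi^*(y))\bigr)\le v(W)+\gamma m .
\]
\end{lemma}

\begin{proof}
We use only \eqref{spread}, whose last sentence is needed only when $\cQ=\cL^b_+$. These conditions pass to quotients, so we can argue by induction on $b$. For $\cQ=\cL^0=S$ the lemma follows from Taylor's formula.

In the other cases normalize $v(W)=0$. Suppose that, on at least half of $\Sigma$, all derivatives of order at most $\mu$ have valuation at least $\mu$, where $\mu$ is standard. We derive a contradiction when $\mu/m$ is large. Say that a function \emph{vanishes strongly} at a point if its derivatives $D^\alpha$ of order at most $\kappa\mu$ have valuation at least $\kappa\mu$ there. The standard constant $\kappa>0$ may decrease from step to step. Neither $\kappa$ nor any implied constant depends on $m$, $\mu$ or $W$.

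\emph{Step 1: extrapolation.}
Let $y(T)$ be as in Lemma \ref{lift}. The given points of $\Sigma$ correspond to a set $\Omega$ of at least $\theta e$ conjugates of $\pi$, where $\theta>0$ is standard. Put $f=\lambda(1-\lambda)\prod Y_i^2$ and $\mu_1=\lfloor\kappa\mu\rfloor$. For $|\alpha|\le\mu_1$, the function $f^{2|\alpha|}D^\alpha W$ is a polynomial with integral coefficients, of degree at most $m$ in $\beta$ and $U$. So for some $a'=o(e)$ the function
\[
G(T)=T^{a'}\,(f^{2|\alpha|}D^\alpha W)(\xi^*(y(T)))
\]
is analytic on $v(T)\ge1/2e$, with valuation at least $-O(m)$. By the chain rule, its first $\mu_1$ Taylor coefficients at each point of $\Omega$ have valuation at least $\mu-o(1)$.

The different of $K/K_0$ has valuation $\mathfrak{d}\le1+v(e)=O(1)$. Hence the Hermite polynomial $H$ that interpolates these Taylor coefficients has coefficients of valuation at least $\mu-2\mathfrak{d}\mu_1-o(1)\ge\mu/2$. The function $G-H$ has at least $\theta e\mu_1$ zeros on the circle $v(T)=1/e$. The Schwarz lemma therefore gives
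\[
v(G(T))\ge\min\{\mu/2,\ \theta\mu_1/2-O(m)\}\qquad\text{for } v(T)=1/e .
\]
So $W$ vanishes strongly at $\xi^*(y(T))$ for every $T$ on this circle at which $v(f)=o(1)$.

\emph{Step 2: a short arc.}
By \eqref{spread}, one of the series $\lambda(T),X_i(T)$ has a term $cT^l$ with $c$ a unit and $0\ne l=o(e)$. Let $p^s$ be the largest power of $p$ that divides all such exponents $l$. The integer $s$ is standard, because $e\le p^{O(1)}$. On the circle, the terms whose exponents are not divisible by $p^s$ are uniformly tiny. Delete them, and write the remaining tuple of series as $\phi(T^{p^s})$. At $\tau=\pi^{p^s}$, some component of $\phi'$ has infinitesimal valuation.

By saturation we can choose an infinitesimal $\epsilon>0$, in the value group, that exceeds all standard multiples of $1/p$, of $p^s/e$, of $a/e$ with $a$ as in Lemma \ref{lift}, and of the absolute values of the valuations of $\lambda$, of $1-\lambda$ and of the affine coordinates of all non-zero standard combinations of the coordinates of $y$. Take $\varrho$ with $v(\varrho)=\epsilon$. The Taylor series of the leaf through $\xi^*(y)$ converge for increments of $(\lambda,X_1,\dots,X_b)$ of valuation at least $\epsilon/2$. Define an arc in this leaf by the increments
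\[
\phi(\tau+\varrho t)-\phi(\tau),\qquad v(t)\ge0 .
\]

The disc $v(T-\pi)\ge\epsilon/p^s$ maps into the same leaf under $\xi^*(y(T))$. Since $T^{p^s}\equiv\tau+(T-\pi)^{p^s}\pmod p$, every point of the arc differs from a point of this image by uniformly tiny increments. The Taylor coefficient of order $l$ of $W$ on the leaf has valuation at least $-O(m)-(l+1)\epsilon$. So Taylor's formula shows that strong vanishing survives a uniformly tiny displacement in the leaf. Hence $W$ vanishes strongly on the arc.

Consider the internal power series converging on $v(t)\ge0$ with Gauss valuation at least $-o(1)$, modulo those whose coefficients are all tiny. They form a domain of characteristic zero, on which $d/dt$ acts. Let $\F$ be the corresponding differential field. The arc gives a non-constant point $\bar y\in\cE^b(\F)$.

Along the arc, consider $\lambda$ or an affine coordinate of a non-zero combination $a(y)$. For $l\ge1$, its coefficient of $t^l$ has valuation at least $l\epsilon/4$. As $p\epsilon$ is infinite, the terms with $l\ge p$ are tiny. So if such a function has derivative zero in $\F$, it is constant up to a tiny error.

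\emph{Step 3: the parameter of $\bar y$ is non-constant.}
Setting $t=0$ shows that the coordinates of $\bar y$ are independent. Regard $W$ as a function on $\cL^b_+$. By a substitution \eqref{action} with finite valuations, make the arc start at $\beta=0$, $U=1$. This changes $v(W)$ by $O(m)$. The arc now defines a horizontal point of $\cL^b_+(\F)$. Divide $W$ by a coefficient of least valuation and apply Lemma \ref{mult}. We find a derivative of order $O(m)$ whose valuation is at most $O(m)$ somewhere on the arc. This contradicts strong vanishing.

\emph{Step 4: the parameter of $\bar y$ is constant.}
It is transcendental over $\Q$, and so non-CM. After a change of coordinates in $\mathrm{GL}_b(\Z)$ we have $\bar y=(\bar y',\bar y'')$, where $\bar y''$ is constant and the $b'\ge1$ coordinates of $\bar y'$ are independent modulo constants. This change does not depend on $W$. After clearing denominators it multiplies $m$ by a constant and preserves $v(W)$. It also preserves strong vanishing, because the denominators vanish only on proper horizontal cosets and so have infinitesimal valuation. By a further tiny displacement we make $\lambda$ and $y''$ exactly constant on the arc.

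Write $\cQ=\cL^{b'}\times_S\cQ''$, and let $\xi''\in\cQ''$ be the projection of $\xi^*(y)$. Let $D^\alpha$ involve only $\lambda$ and the abscissas of $y''$. The restriction of $f^{2|\alpha|}D^\alpha W$ to the fiber $\cL_\lambda^{b'}$ above $\xi''$ has degree $O(m+|\alpha|)$, and degree $O(m)$ in $\beta$. Argue as in Step 3, using the second case of Lemma \ref{mult}. After decreasing $\kappa$, we find that all coefficients of this restriction have valuation at least $\kappa\mu$ whenever $|\alpha|\le\kappa\mu$.

Expand $W=\sum W_lM_l$. Here the $M_l$ are monomials in the coordinates $X_i,Y_i,\beta_i$ of $\cL^{b'}$, at most linear in each $Y_i$, and the $W_l$ are polynomials on $\cQ''$ of degree $O(m)$. Leibniz's rule and induction on $|\alpha|$ show that every $W_l$ vanishes strongly at $\xi''$.

Steps 2 and 4 apply with the same change of coordinates at every conjugate of $\pi$, since the arcs can be chosen to be conjugate. Some $W_l$ has $v(W_l)=0$, and it contradicts the lemma for $\cQ''$.
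\end{proof}

\begin{proof}[Proof of Proposition \ref{ram}]
Write $\dim\cQ=3b+1+c$, with $c\in\{0,3\}$. Adjoin to the algebra of Proposition \ref{coset} the coordinates of the points $\xi^*(y(x_i))\in\cQ$, together with the values of $1/f$. The normalizing constants in $\xi^*$ add $O(1)$ to $\delta$. If $c=3$, the matrices $U$ add at most $3r$. If $\mathbf{B}$ is vertical, they are Taylor transports of the first one and add at most $3$. So
\[
\delta\le r(2b-1+c)+\gamma_0,
\]
with $\gamma_0$ independent of $r$. Fix $r>\gamma_0+1$.

Let $\gamma$ be the constant of Lemma \ref{key}. We look for a non-zero polynomial function $W$ on $\cQ^r$ over $\Q$, of degree at most $m$ in each factor. We require that all its derivatives of order at most $\gamma m$ in each factor have valuation greater than $r\gamma m$ at every independent tuple. There are $\gg m^{r(3b+1+c)}$ unknowns. By Lemma \ref{hilb}, the number of linear conditions is
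\[
\ll m^{r(b+1)}\,m^{r(2b-1+c)+\gamma_0+1}=m^{r(3b+c)+\gamma_0+1}.
\]
So $W$ exists for large standard $m$, and $v(W)=0$.

Now apply Lemma \ref{key} in one factor after another. At each stage apply it to a coefficient, with respect to the remaining factors, of least valuation, and choose the point so that the tuple stays independent. We obtain an independent tuple and one of the above derivatives whose valuation there is at most $r\gamma m$. This is a contradiction.
\end{proof}

\section{Counting points of bounded ramification}

\begin{proposition}\label{unram}
For every $e_0$ there is $\nu$ such that, for all $p$ and $\Lambda$, at most $p^\nu$ of the $\nu$-general solutions for $\Lambda$ have ramification index at most $e_0$.
\end{proposition}

We need a $p$-adic counterpart of Yomdin's quantitative Sard theorem \cite{Yom}. In the next lemma $p$ is an ordinary prime.

\begin{lemma}\label{sard}
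Let $G\in\overline{\Z}_p[T_1,\dots,T_N]$ have degree at most $\Delta$, where $\Delta\ge2$. Let $l,l'$ be rational numbers with $l'<l-N\log_p\Delta$. Let $\mathcal{C}$ be the set of integral points at which all $\partial G/\partial T_i$ have valuation at least $l$. Then $G(\mathcal{C})$ meets at most $\Delta^N$ residue classes of any disc $\{t:v(t-t_0)\ge l'\}$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\mathbb{A}^{2N+1}$ be the graph of $(p^{-l}\nabla G,\,g)$, where $g=p^{-l'}(G-t_0)$. It has degree at most $\Delta^N$, so the special fiber of its closure has at most $\Delta^N$ components. If the lemma fails, the reduction of $g$ is non-constant on one of them.

Cut with $N-1$ hyperplanes whose reductions are general. We get a curve in $\Gamma$ of degree at most $\Delta^N$ such that $g$ is non-constant on a component of its reduction. After a finite extension, the normalized model of this curve has reduced special fiber. A general smooth point above that component gives an open unit disc in the curve, with parameter $t$, on which all the coordinates are integral power series. The reduction of $g-g(0)$ has some order $i$ with $1\le i\le\Delta^N$. The coefficient of $t^{i-1}$ in $dG/dt$ then has valuation $l'+v(i)<l$. But by the chain rule it has valuation at least $l$.
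\end{proof}

Suppose that Proposition \ref{unram} fails. In setting (U) we then have a large set of solutions defined over $\Q_p^{\mathrm{nr}}(p^{1/e_0!})$. Section \ref{sec:cosets} provides $\Sigma$, $\mathbf{B}$ and $y$.

Choose a compatible system of roots of $p$, and let $\sigma$ fix them. Take the union, over all standard $e$, of the internal fields $\Q_p^{\mathrm{nr}}(p^{1/e})$, and let $\kk$ be its residue field modulo tiny elements. This is a field of Puiseux series in $p$ over an algebraically closed field of characteristic zero. So $\kk$ is algebraically closed, and $\sigma$ acts on it.

By Section \ref{sec:ultra}, an internal function on $\Sigma$ is either tiny on a large subset, or has valuation bounded above by a standard number outside a set that is not large. By \eqref{spread} we may therefore assume that Lemma \ref{frob} applies at all points of $\Sigma$, with the same polynomials.

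For standard $l$, consider the tuple formed by $y,\sigma y,\dots,\sigma^ly$ and the values of the $l$ links between consecutive terms. Let $W_l$ be the Zariski closure over $\kk$ of its reductions. Shrinking $\Sigma$, we may assume for all $l$ that $W_l$ does not change when $\Sigma$ is replaced by a large subset. Then $W_l$ is irreducible, and each of its dense open subsets receives a large subset of $\Sigma$. Put $\F_l=\kk(W_l)$ and $\F_\infty=\bigcup_l\F_l$. Then $\sigma$ induces an injective endomorphism of $\F_\infty$.

An element $g\in\F_\infty$, multiplied by a standard power of $p$, lifts to an integral function on a large subset of $\Sigma$. Its values lie in some $\Q_p^{\mathrm{nr}}(\varpi)$, where $\varpi$ is a root of $p$ of standard order. We shall use the following criterion.
\begin{equation}\label{crit}
\parbox{0.85\textwidth}{Suppose that, for every standard $i$, the values of $g$ occupy at most $p^{O_i(1)}$ residue classes in each disc of radius $|\varpi|^i$. Then $g\in\kk$.}
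\end{equation}
Indeed, $g$ then takes $p^{O_i(1)}$ values modulo $\varpi^i$. So there is a decreasing sequence of large sets, on the $i$-th of which $g$ is constant modulo $\varpi^i$. Their intersection contains a large set.

\begin{lemma}\label{indep}
If $g\in\F_\infty\setminus\kk$, then $g,\sigma g,\sigma^2g,\dots$ are algebraically independent over $\kk$.
\end{lemma}

\begin{proof}
Otherwise $G(g,\dots,\sigma^lg)$ is tiny for some polynomial $G$ with non-zero reduction. On a disc write $g=g_0+\varpi^it$. The polynomial $G(g_0+\varpi^it_0,\dots,\sigma^lg_0+\varpi^it_l)$ has finite Gauss valuation. Normalize it and reduce modulo $\varpi$. We get $\bar G\neq0$ with $\bar G(\bar t,\bar t^p,\dots,\bar t^{p^l})=0$. As $p>\deg\bar G$, this is a non-trivial equation for $\bar t$ of degree at most $p^{l+1}$. Now apply \eqref{crit}.
\end{proof}

Consider the $\kk$-derivations of $\F_l$ for which the $l$ pairs $(F,\Psi)$ satisfy the differential equations of a link. By integrability they form a Lie algebra. A commuting basis of it makes $\F_l$ a differential field.

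\begin{lemma}\label{const}
The field of constants of $\F_l$ is $\kk$.
\end{lemma}

\begin{proof}
Let $g$ be a constant. On a dense open subset of $W_l$, the form $dg$ is a linear combination of the $1$-forms that express the link equations.

Take as variables $T$ the coordinates on $W_l$, the function $g$, and the rational functions occurring in Lemma \ref{frob}, all scaled to be integral on a large subset of $\Sigma$. Let $H_1,H_2,\dots$ be the following finitely many internal polynomials in $T$, scaled to have integral coefficients: lifts of generators of the ideal of algebraic relations over $\kk$ among the variables, and the differences between the entries of the links and their approximations from Lemma \ref{frob}. They have degree $p^{O(1)}$ and are tiny at our points.

On a large subset of $\Sigma$ there are therefore integral numbers $c_i$, depending on the point, such that $p^{\kappa}dg-\sum c_i\,dH_i$ is tiny at the point. Here $\kappa$ is a fixed standard integer. Put
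\[
G(T,c)=p^{\kappa}g-\sum c_iH_i(T).
\]
At the resulting points $(T,c)$, all partial derivatives of $G$ are tiny, and $G$ differs from $p^\kappa g$ by a tiny amount. Lemma \ref{sard}, with $\Delta=p^{O(1)}$, shows that \eqref{crit} applies.
\end{proof}

\begin{lemma}\label{power}
There is a standard $N\ge1$ such that, for all $l$, the points $y,\sigma^Ny,\dots,\sigma^{N(l-1)}y$ over $\F_{Nl}$ have $\rho=lb$. They have $s=l$ if $\mathbf{B}$ is horizontal, and $s=0$ if $\mathbf{B}$ is vertical.
\end{lemma}

\begin{proof}
If $\mathbf{B}$ is horizontal, \eqref{spread} shows that $\lambda\notin\kk$ and that the coordinates of $y$ are independent. By Lemma \ref{indep} we can take $N=1$.

If $\mathbf{B}$ is vertical, then $E=E_\lambda$ is a non-CM curve over $\kk$. By \eqref{spread} the coordinates of $y$ are independent in $M=(E(\F_\infty)/E(\kk))\otimes\Q$. If the curves $\sigma^iE$ are pairwise non-isogenous, take $N=1$.

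Otherwise there is an isogeny $\iota:\sigma^fE\to E$ with $f\ge1$, and $\tau=\iota\sigma^f$ acts on $M$. Lemma \ref{indep}, applied to abscissas, shows that $M$ is a torsion-free $\Q[\tau]$-module. So the submodule generated by the coordinates of $y$ is free. Express these coordinates in a basis, and let $N'$ exceed the degrees of all the polynomials in $\tau$ that occur. Then $N=fN'$ has the required property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unram}]
Take $l=2b+4$. Let $\F'\subseteq\F_{Nl}$ be generated over $\kk$ by the $l$ points of Lemma \ref{power} and the composite links between consecutive ones. Put $t=\td_{\kk}\F'$. Corollary \ref{links}(2) and Lemma \ref{const} give
\begin{equation}\label{lower}
t\ge3s+2lb-2b-3 .
\end{equation}

Let $\fA$ be the algebra of Proposition \ref{coset}. Join its $l$ conjugates $\sigma^{Ni}\fA$, $0\le i<l$, and adjoin the linear parts of the composite links at $x_1,\dots,x_r$. These matrices have determinant $p^N$. If $\mathbf{B}$ is horizontal, they add at most $3lr+1$ to $\delta$. If $\mathbf{B}$ is vertical, they add $O(1)$: since $F$ is horizontal, the matrices at $x_j$ are products of those at $x_1$ with Taylor transports.

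The translation parts of the links then lie in the algebra too, because the links take $\xi(y)$ to $\xi(\sigma^Ny)$, and so on. The resulting algebra has
\[
\delta\le r\bigl(l(2b-1)+3s\bigr)+\gamma,
\]
with $\gamma$ independent of $r$.

On the other hand, the points of $\Sigma$ that reduce into a given proper subvariety of $W_{Nl}$ lie in an internal set that is not large. By saturation we can choose an independent tuple in which each $x_j$ reduces to a generic point of $W_{Nl}$ over a countable field of definition containing the previous reductions. At this tuple, the values of the generators of $\F'$ have transcendence degree at least $rt$ over $\Q$. Apply Lemma \ref{hilb} and let $r\to\infty$. We get $t\le l(2b-1)+3s$, which contradicts \eqref{lower} because $l>2b+3$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We argue by induction on $n$. For $n=1$ no point has $d+1\geq2$ independent relations.

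Let $e_0$ be as in Proposition \ref{ram}, and let $\nu_1$ be the integer that Proposition \ref{unram} attaches to $e_0$. Put $j=\nu_1+1$, and let $\nu\ge\nu_1$ be large enough for Proposition \ref{ram} with this $j$.

For $i\le\nu$, the variety $\pi_{L_i}(\cV)$ lies in a smaller power of $\cE$ and satisfies the hypotheses of the theorem. Let $Z$ be the union, over $i\le\nu$, of the preimages in $\cV$ of their exceptional sets, of the sets $Z_i$, and of the zero sets of the $f_i(\lambda)$. Enlarge $Z$ so that it is defined over $k$.

Let $x\in(\cV\setminus Z)(\Qbar)$ have a group of relations $\Lambda$ of rank greater than $d$. If $\operatorname{rank}(\Lambda\cap L_i)>\dim\pi_{L_i}(\cV)$ for some $i\le\nu$, the inductive hypothesis applies to $\pi_{L_i}(x)$, which has the same parameter. So we may assume that this does not happen.

Put $D=[k(x):k]$ and $P=D^{1/j}$. We may assume that $P$ is larger than any given constant. Let $p$ be a prime in $[P,2P]$. The $D$ conjugates of $x$ in $\cV(\Qbar_p)$ all have the relations $\Lambda$, and their ramification indices are at most $D\le p^j$. By Propositions \ref{ram} and \ref{unram}, at most $(2P)^{\nu_1}\le D/2$ of them are $\nu$-general. Each of the others has $|v(f_i(\lambda))|>1/\nu$ for some $i\le\nu$.

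Sum over the conjugates and over the primes in $[P,2P]$. By the definition of the height we obtain
\[
\frac{D}{2\nu}\sum_{P\le p\le2P}\log p\ \le\ 2[k:\Q]\,D\sum_{i\le\nu}h\bigl(f_i(\lambda(x))\bigr)\ \le\ \gamma D\bigl(1+h(\lambda(x))\bigr).
\]
Chebyshev's estimate gives $P\le\gamma(1+h(\lambda(x)))$. Since $[\Q(\lambda(x)):\Q]\le[k:\Q]P^j$, Theorem \ref{main} follows. \qed

\end{document}
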